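# Kac's Theorem for Symmetric Quivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** A symmetric quiver encodes a classification problem for linear maps and symmetric or skew-symmetric forms. We determine the dimension vectors of the indecomposable representations of every symmetric quiver, over an algebraically closed field of characteristic different from 2. They are the positive roots of a folded, possibly non-reduced, root system. We also decide which roots of the underlying quiver carry a self-dual indecomposable. Over finite fields the indecomposables are counted by polynomials invariant under the folded Weyl group, and we prove an analogue of Kac's positivity conjecture.

## Introduction

Kac proved that the dimension vectors of the indecomposable representations of a quiver are the positive roots of its root system [K1], [K2]. He showed that over $\mathbb F_q$ the absolutely indecomposable representations of a given dimension are counted by a polynomial in $q$, and conjectured that its coefficients are non-negative. This was proved in [CV] for indivisible dimension vectors and in [HLV] in general.

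Symmetric quivers extend quiver theory to orthogonal and symplectic groups. Derksen and Weyman classified those of finite and tame type [DW]. Shmelkin allowed arbitrary signs, and found that in these types the dimension vectors of the indecomposables form root systems [Sh]. Later work includes [Sa] on saturation and [Pi] on the affine case. To our knowledge, an analogue of Kac's theorem for wild symmetric quivers has remained open. The exception is an involution that fixes nothing (the mixed graphs of [Se], [HS]). There Kac's argument needs little change, and we claim no novelty.

Our starting point is Aragona's work on semi-invariants [A]. He reflects simultaneously at a sink $x$ and at its mirror image $\sigma x$, and controls the effect by the duality between Grassmannians of complementary dimension. This requires $x$ and $\sigma x$ to be distinct and non-adjacent. We show that the same duality works at the remaining real nodes if it is applied to the radical of a bilinear form. We do not obtain a functor there, but we do obtain an equality of counts over finite fields.

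Let $\mathbb K$ be algebraically closed of characteristic different from 2. A self-dual indecomposable representation of the underlying quiver $Q$ has a sign, $+$ or $-$. The indecomposable symmetric representations are those of sign $+$ and the *hyperbolic* ones $I\oplus\nabla I$, where $I$ is any other indecomposable. In Section 1.2 we attach to a symmetric quiver a set of positive roots $\Phi_+$ and a Weyl group $W$. The group $W$ is generated by reflections $r_i$ at *real nodes*, which have five types: G, O, Sp, S and $\Lambda$.

**Theorem 1.** *The dimension vectors of the indecomposable symmetric representations are exactly the elements of $\Phi_+$. A real root carries exactly one indecomposable, unless it is conjugate to the simple root of a node of type S, in which case it carries exactly two.*

**Theorem 2.** *Let $\alpha$ be a positive root of $Q$ with $\sigma\alpha=\alpha$.*

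*(i) If $\alpha$ is real, it is $W$-conjugate to $e_x$ for a node of type O or Sp, or to $e_x+e_{\sigma x}$ for a node of type S or $\Lambda$. Its indecomposable has sign $+$ in types O and S, and sign $-$ in types Sp and $\Lambda$.*

*(ii) If $\alpha$ is imaginary, put $\alpha'=\alpha$ when $(\alpha,\alpha)<0$, and let $\alpha'$ be the primitive vector on the ray of $\alpha$ when $(\alpha,\alpha)=0$. A self-dual indecomposable of dimension $\alpha$ exists unless $\alpha'$ is odd both at an orthogonal vertex and at a symplectic vertex. In that case none exists.*

Now let $q$ be odd and $\mathbb K=\overline{\mathbb F}_q$. Among the Frobenius-stable isometry classes of dimension $\alpha$, let

- $A^+_\alpha(q)$ count the indecomposables of sign $+$;
- $H_\alpha(q)$ count the hyperbolic indecomposables;
- $E_\alpha(q)$ count the symmetric representations with no non-zero orthogonal summand of the form $J\oplus\nabla J$.

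**Theorem 3.** *The functions $A^+_\alpha$ and $H_\alpha$ are polynomials in $q$ that do not depend on the orientation. If $i$ is a real node and $\alpha$ is not supported on $i$, then $A^+_{r_i\alpha}=A^+_\alpha$ and $H_{r_i\alpha}=H_\alpha$.*

**Theorem 4.** *The function $E_\alpha$ is a polynomial in $q$ with non-negative integer coefficients.*

The polynomial $A^+_\alpha$ can have negative coefficients (Example 3.1), so Theorem 4 is the appropriate form of positivity. We give no closed formula for the degrees of these polynomials. Nor do we list which signs occur for imaginary roots that are even at every fixed vertex.

For an automorphism that preserves the direction of the arrows, Kac's theorem was extended by Hubery [Hu]; see also [DX]. Forms and signs do not arise there. Our use of finite fields follows Kac, and the proof of Theorem 4 adapts the method of [HLV]. Jakob and Yun have carried out a related count for $G$-bundles on curves [JY].

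Chapter 1 sets up the reflections and proves Theorem 3. This reduces Theorems 1 and 2 to single nodes and to the fundamental region, which are treated in Chapter 2. Chapter 3 proves Theorem 4. The Appendix states the results on quivers and finite Lie algebras that we quote.

## Chapter 1. Reflections and counting

### 1.1 Symmetric quivers

**Definition 1.1.** A *symmetric quiver* $(Q,\sigma,s)$ consists of:

- a finite quiver $Q$, in which loops and oriented cycles are allowed;
- involutions $\sigma$ of $Q_0$ and $Q_1$ with $t\sigma a=\sigma ha$;
- a function $s:Q_0\sqcup Q_1\to\{\pm1\}$ constant on $\sigma$-orbits.

A fixed vertex $x$ is *orthogonal* if $s(x)=1$ and *symplectic* if $s(x)=-1$.

**Definition 1.2.** A *symmetric representation* is a representation $V$ of $Q$ with perfect pairings between $V_x$ and $V_{\sigma x}$ such that

$$\langle v,w\rangle=s(x)\langle w,v\rangle\qquad(v\in V_x,\ w\in V_{\sigma x}),$$

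$$\langle V(a)v,w\rangle=s(a)\langle V(\sigma a)w,v\rangle\qquad(v\in V_{ta},\ w\in V_{\sigma ha}).$$

It is *indecomposable* if it is non-zero and is not an orthogonal sum of two non-zero symmetric representations.

Thus a fixed arrow carries a symmetric or skew-symmetric form. The orthogonal and symplectic representations of [DW] and [A] are the cases where $s$ is constant on vertices and takes the opposite value on arrows.

The duality is $(\nabla V)_x=V_{\sigma x}^*$, with $(\nabla V)(a)=s(a)s(ta)V(\sigma a)^*$. It does not change when $s$ is replaced by $-s$. We use the Krull–Schmidt theory of forms in the following version ([QSS], [Se], [DW]).

**Proposition 1.3.** *Over $\mathbb K$ the following hold.*

*(i) An indecomposable representation $I\cong\nabla I$ of $Q$ has a symmetric structure for exactly one of $s$ and $-s$. We say accordingly that it has sign $+$ or $-$.*

*(ii) The indecomposable symmetric representations are the $I$ of sign $+$ and the $I\oplus\nabla I$ for all other indecomposable $I$. Symmetric representations are isometric as soon as they are isomorphic. Hence decomposition into indecomposables is unique up to isometry.*

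*(iii) Modulo a connected unipotent group, the isometry group is a product with one factor for each class of indecomposable summands. For a summand of multiplicity $m$, this factor is $O_m$, $Sp_{2m}$ or $GL_m$, according as $I$ has sign $+$, has sign $-$, or is not self-dual.*

### 1.2 The root system

Let $(\ ,\ )$ be the symmetrized Euler form on $\mathbb Z^{Q_0}$, and let $e_x$ be the standard basis. A vector is *symmetric* if $\sigma$ fixes it. Let $L$ be the lattice of symmetric vectors that are even at every symplectic vertex.

A *node* is a $\sigma$-orbit $i=\{x,\sigma x\}$ of vertices. Put $\varepsilon_i=e_x+e_{\sigma x}$ if $x\ne\sigma x$. Put $\varepsilon_i=e_x$ if $x$ is orthogonal, and $\varepsilon_i=2e_x$ if $x$ is symplectic. These vectors form a basis of $L$.

The node $i$ is *real* if $(\varepsilon_i,\varepsilon_i)>0$. The possibilities are the following.

| Type | Vertices | Arrows with both ends in $i$ |
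|---|---|---|
| G | $x\ne\sigma x$ | none |
| O | $x$ orthogonal | none |
| Sp | $x$ symplectic | none |
| S | $x\ne\sigma x$ | one, with sign $+1$ |
| $\Lambda$ | $x\ne\sigma x$ | one, with sign $-1$ |

For real $i$, let $r_i$ be the reflection in $\varepsilon_i$, acting on symmetric vectors. For each $\sigma$-orbit of arrows joining $i$ to another node, take the value of $\alpha$ at that other node, and let $w$ be the sum of these values. Then $r_i$ changes only $\alpha_x=\alpha_{\sigma x}$, by

$$\alpha_x\mapsto w-\alpha_x\ \text{ in type G},\qquad \alpha_x\mapsto 2w-\alpha_x\ \text{ in the other types}.\tag{1}$$

In particular, $r_i$ preserves parity at every fixed vertex. It is the restriction of $r_xr_{\sigma x}$, $r_x$ or $r_xr_{\sigma x}r_x$, an element of the Weyl group of $Q$ that commutes with $\sigma$.

**Definition 1.4.** Let $W$ be the group generated by the $r_i$. Let $\Pi$ consist of the $\varepsilon_i$ for real $i$, together with the $2\varepsilon_i$ for $i$ of type $\Lambda$. Let $\mathcal F$ be the set of non-zero $\alpha\in L$ such that:

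- $\alpha\ge0$;
- $(\alpha,\varepsilon_i)\le0$ for all $i$;
- the support of $\alpha$ is connected in the graph of nodes.

Then $\Phi_+$ is the set of non-negative vectors in $W\Pi\cup W\mathcal F$. The roots in $W\Pi$ are *real*.

If all nodes are real, $\Phi_+$ is the positive system of the generalized Cartan matrix $2(\varepsilon_i,\varepsilon_j)/(\varepsilon_i,\varepsilon_i)$, enlarged by the doubles of the real roots of type $\Lambda$.

**Example 1.5.** Consider $k\ge3$ lines in an orthogonal space of dimension $n$. The quiver has arrows $y_j\to x\to\sigma y_j$ and is wild. The vector $(n;1,\dots,1)$ is a real root for $n=1$ and lies in $\mathcal F$ for $2\le n\le k$. Reflection at the fixed vertex sends $n$ to $2k-n$. By Theorem 1, indecomposable configurations exist exactly for $1\le n\le 2k-1$. For $n>k$ the general configuration decomposes, and reflections at the $y_j$ only increase the dimension vector.

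### 1.3 Reflections for symmetric quivers

Let $q$ be odd. Besides symmetric representations over $\mathbb F_q$, we use *Hermitian representations* over $\mathbb F_{q^2}$. These are defined as in Definition 1.2, with sesquilinear pairings and with both right-hand sides conjugated.

Let $M=\sum M_\alpha(q)z^\alpha$ count the isometry classes of symmetric representations, all forms at the orthogonal vertices being allowed. Let $M'$ count those of Hermitian representations. Every argument in this section applies to both series.

**Lemma 1.6.** *The series $M$ and $M'$ do not change when the arrows in a $\sigma$-orbit are reversed.*

*Proof.* Fix the spaces $V_x$ and their pairings. The representations form a linear representation over $\mathbb F_q$ of the isometry group, with one summand for each orbit of arrows. Reversing an orbit replaces its summand by the dual. An element has equally many fixed vectors in a representation and in its dual, so Burnside's formula gives the claim. $\square$

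**Lemma 1.7.** *A group acting linearly on a finite vector space has equally many orbits on the flags with steps $(j_0,\dots,j_m)$ and on the flags with steps $(j_m,\dots,j_0)$.*

*Proof.* A matrix is similar to its transpose. Passing to annihilators shows that it fixes equally many flags of the two types. Apply Burnside's formula. $\square$

In the next lemma, a *form* is a possibly degenerate form of one given symmetry type.

**Lemma 1.8.** *Fix a vector space $Z$. Consider triples $(X,b,f)$, where $b$ is a form on $X$ and $f:Z\to X$ is linear. Their isomorphism classes over $Z$ correspond, equivariantly under $GL(Z)$, to the following data:*

- *a form $\phi$ on $Z$;*
- *subspaces $N_1\subset N_2\subset\operatorname{rad}\phi$;*
- *an isometry class of spaces $X_0$ with a form.*

*We have*

$$\dim X=\operatorname{rk}\phi+\dim(N_2/N_1)+2\dim(\operatorname{rad}\phi/N_2)+\dim X_0 .$$

*The form $b$ is non-degenerate exactly when $N_1=N_2$ and $X_0$ is non-degenerate.*

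*Proof.* Put $\phi=f^*b$, $N_1=\ker f$ and $N_2=f^{-1}(\operatorname{rad}b)$. Choose complements

$$N_2=N_1\oplus Z_1,\qquad \operatorname{rad}\phi=N_2\oplus Z_2,\qquad Z=\operatorname{rad}\phi\oplus Z_3 .$$

The space $f(Z_3)$ is non-degenerate, so it splits off. In its orthogonal complement, $f(Z_2)$ is totally isotropic and meets the radical trivially. It is therefore a maximal isotropic subspace of a hyperbolic space, which also splits off. Finally $f(Z_1)$ lies in the radical of what remains. Hence

$$X\cong Z_3\perp(Z_2\oplus Z_2^*)\perp Z_1\perp X_0,$$

with $f$ the evident map. Witt cancellation shows that the class of $X_0$ is well defined. The same formula constructs a triple from any data. $\square$

From now on, a quantity indexed by a vector that is not integral and non-negative is zero.

**Proposition 1.9.** *Let $i$ be real, and let $\alpha$ be a symmetric vector not supported on $i$. Then $z^\alpha$ and $z^{r_i\alpha}$ have equal coefficients in $\log M$. The same holds for $\log M'$.*

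*Proof.* Let $M_i$ count the representations supported on $i=\{x,\sigma x\}$. We show that $M/M_i$ is $r_i$-invariant. Its logarithm is then invariant too, and $\log M_i$ is supported on $i$, so the proposition follows.

If $x\neq\sigma x$, use Lemma 1.6 to make every arrow between $x$ and another node point to $x$. In types S and $\Lambda$, make the inner arrow point from $x$ to $\sigma x$. In all five types, each orbit of arrows joining $i$ to another node now contains exactly one arrow with head $x$.

Let $U$ be the restriction of a representation to the complement of $i$. Let $Z$ be the sum of the spaces $U_{ta}$ over the arrows just described, so that $\dim Z=w$. The representation is determined by $U$, a map $f:Z\to V_x$, and, outside type G, a form on $V_x$. This form is non-degenerate in types O and Sp, and arbitrary of the prescribed symmetry in types S and $\Lambda$.

*Type G.* The pair $(V_x,f)$ is classified by $\ker f$ and $\dim\operatorname{coker}f$. The cokernel accounts for the factor $M_i$. In $M/M_i$, the coefficient with $\alpha_x=j$ is therefore a sum, over $U$, of the number of orbits of $\operatorname{Aut}U$ on subspaces of codimension $j$ in $Z$. By Lemma 1.7 it is invariant under $j\mapsto w-j$. This is the numerical effect of the reflection functor of [A].

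*The other types.* Apply Lemma 1.8. The space $X_0$ accounts for the factor $M_i$. Thus $M/M_i$ counts the classes of pairs $(U,\phi)$ together with an orbit of $\operatorname{Aut}(U,\phi)$ on flags $N_1\subset N_2\subset\operatorname{rad}\phi$.

Let $(j_0,j_1,j_2)$ be the steps of the flag; in types O and Sp we have $j_1=0$. Then

$$w=\operatorname{rk}\phi+j_0+j_1+j_2,\qquad \alpha_x=\operatorname{rk}\phi+j_1+2j_2 .$$

By Lemma 1.7, exchanging $j_0$ and $j_2$ preserves the number of orbits. It replaces $\alpha_x$ by $2w-\alpha_x$, which is the reflection (1). $\square$

### 1.4 Proof of Theorem 3

Work over $\overline{\mathbb F}_q$, and let $F$ denote Frobenius. Let $A_\beta(q)$ be the Kac polynomial of $Q$. Let $A'_\alpha(q)$ be the number of indecomposables $I$ of dimension $\alpha$ with $FI\cong\nabla I$. Put

$$P_\alpha=\sum_{\beta+\sigma\beta=\alpha}A_\beta .$$

Consider the $F$-stable orbits $\{I,\nabla I\}$ with $\dim I+\dim\nabla I=\alpha$. Each contributes exactly 2 to $P_\alpha+A'_{\alpha/2}$. Removing those of sign $+$ gives

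$$H_\alpha=\tfrac12\big(P_\alpha+A'_{\alpha/2}\big)-A^+_{\alpha/2}.\tag{2}$$

Automorphism groups of representations of $Q$ are connected. By Lang's theorem, Hermitian representations therefore correspond to the classes over $\overline{\mathbb F}_q$ fixed by $F\nabla$. So $M'$ is the product of $(1-z^{\dim\mathcal O})^{-1}$ over the $F\nabla$-orbits $\mathcal O$ of indecomposables, where $\dim\mathcal O$ is the total dimension of the orbit. Taking logarithms,

$$\log M'=\sum_{n\text{ odd}}\frac1n\sum_\alpha A'_\alpha(q^n)z^{n\alpha}+\sum_{n\ge1}\frac1{2n}\sum_\alpha P_\alpha(q^{2n})z^{n\alpha}.\tag{3}$$

The $\mathbb F_q$-forms of an $F$-stable symmetric representation correspond to the $F$-conjugacy classes in the component group of its isometry group. By Proposition 1.3(iii) there are $2^c$ of them, where $c$ is the number of $F$-orbits of distinct summands of sign $+$. Thus

$$M=\prod_{\mathcal O\text{ hyperbolic}}\frac1{1-z^{\dim\mathcal O}}\ \prod_{\mathcal O\text{ of sign }+}\frac{1+z^{\dim\mathcal O}}{1-z^{\dim\mathcal O}},$$

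where $\mathcal O$ now runs over $F$-orbits of indecomposable symmetric representations. Hence

$$\log M=\sum_{n\ge1}\frac1n\sum_\alpha\big(H_\alpha+2A^+_\alpha-A^+_{\alpha/2}\big)(q^n)\,z^{n\alpha}.\tag{4}$$

Equations (2)–(4) determine $A'_\alpha$, $A^+_\alpha$ and $H_\alpha$ by a linear recursion along the ray of $\alpha$. The inputs are $P$ and the coefficients of $\log M$ and $\log M'$. The inputs are independent of the orientation and invariant under $r_i$, by Lemma 1.6, Proposition 1.9 and (A.1). So the same is true of $A^+_\alpha$ and $H_\alpha$.

It remains to show that $M_\alpha$ and $M'_\alpha$ are polynomials. By Burnside's formula, each is a sum of terms $|\mathbb V^g|/|Z(g)|$. Here $g$ runs over the classes of isometries of graded spaces with pairings, $\mathbb V$ is the space of representations, and $Z(g)$ is the centralizer.

By [Wa], such a class is given by Jordan types attached to irreducible polynomials. In the symmetric case there is also a discriminant for each orthogonal multiplicity space at the eigenvalues $\pm1$. Group the classes by the Jordan types, the degrees of the polynomials and their behaviour under reciprocity, keeping the eigenvalues $\pm1$ separate in the symmetric case. Within each group:

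- The number of choices of irreducible polynomials is a polynomial in the odd number $q$.
- The dimension of $\mathbb V^g$ is constant and independent of $q$. The only point to check concerns a Jordan block of size $n$ with eigenvalue $\pm1$. By the Cayley transform, its invariant symmetric and skew-symmetric forms have dimensions $\lceil n/2\rceil$ and $\lfloor n/2\rfloor$ in every odd characteristic.
- The order $|Z(g)|$ is a fixed power of $q$ times a product of orders of finite classical groups. After summing over the discriminants, $1/|Z(g)|$ becomes a rational function of $q$.

So $M_\alpha$ and $M'_\alpha$ are rational functions with integer values at all odd prime powers. Such functions are polynomials. $\square$

## Chapter 2. Dimension vectors of the indecomposables

For fixed $\alpha$, the assertions of Theorems 1 and 2 about representations are first-order statements about $\mathbb K$. We may therefore assume that $\mathbb K=\overline{\mathbb F}_p$ with $p$ odd.

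Every class is then fixed by a power of Frobenius. By Theorem 3, the number of indecomposable symmetric representations of dimension $\alpha$, finite or not, is preserved by $r_i$ whenever $\alpha$ is not supported on $i$. Applying Theorem 3 to $s$ and to $-s$ gives the same conclusion for the self-dual indecomposables of each sign.

### 2.1 General representations in the fundamental region

For $\alpha\in L$ with $\alpha\ge0$, let $\mathbb V_\alpha$ be the space of symmetric representations on a fixed graded space with pairings. Let $K_\alpha$ be the isometry group. Then

$$d(\alpha):=\dim\mathbb V_\alpha-\dim K_\alpha=-\tfrac14(\alpha,\alpha)+\tfrac12\ell(\alpha),$$

where

$$\ell(\alpha)=\sum_{x=\sigma x}s(x)\alpha_x+\sum_{a=\sigma a}s(a)\alpha_{ta}.$$

Replacing $s$ by $-s$ changes the sign of $\ell$.

**Lemma 2.1.** *Let $\alpha\in\mathcal F$ have connected support in $Q$. Assume that $(\alpha,\alpha)<0$ or that $\alpha$ is primitive in $\mathbb Z^{Q_0}$. Then the general element of $\mathbb V_\alpha$ is an indecomposable symmetric representation. It has sign $+$ if $\ell(\alpha)\ge0$, or if $\alpha$ is odd at some fixed vertex.*

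*Proof.* Let $0<\beta<\alpha$, and put $u_x=\beta_x/\alpha_x$ on the support. As in [K1],

$$(\beta,\alpha-\beta)=\sum_xu_x(1-u_x)\alpha_x(\alpha,e_x)-\sum_a\alpha_{ta}\alpha_{ha}(u_{ta}-u_{ha})^2 .$$

This is non-positive. If it vanishes, then $u$ is constant and $(\alpha,\alpha)=0$, which the hypothesis excludes. So $(\beta,\alpha-\beta)<0$.

The orthogonal sums of dimensions $\beta$ and $\gamma=\alpha-\beta$ form the image of

$$K_\alpha\times^{K_\beta\times K_\gamma}(\mathbb V_\beta\times\mathbb V_\gamma).$$

This image has codimension at least $d(\alpha)-d(\beta)-d(\gamma)=-\frac12(\beta,\gamma)>0$. The first claim follows.

A hyperbolic representation has dimension $\beta+\sigma\beta$, which is even at every fixed vertex. For given $\beta$, these representations form the image of $K_\alpha\times^{GL(\beta)}\operatorname{Rep}(Q,\beta)$. Its codimension is at least

$$d(\alpha)+\tfrac12(\beta,\beta)=\tfrac12\ell(\alpha)-\tfrac12(\beta,\sigma\beta),$$

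which is positive when $\ell(\alpha)\ge0$. $\square$

### 2.2 Symmetric quivers of tame type

Let $Q$ be an extended Dynkin quiver with minimal imaginary root $\delta$. We use the representations $I[m]$ of (A.2). Their uniqueness gives $\nabla(I[m])\cong(\nabla I)[m]$. In particular, $I[m]$ is self-dual if and only if $I$ is.

**Lemma 2.2.** *If $m\delta\in L$ with $m\geq 1$, there is an indecomposable symmetric representation of dimension $m\delta$.*

*Proof.* *Suppose $m=2n+1$.* Then $\delta\in L$, and Lemma 2.1 gives an indecomposable symmetric representation of dimension $\delta$.

If it is hyperbolic, then $\delta=\beta+\sigma\beta$ for a root $\beta$. Since $\delta$ is primitive, $\beta\neq\sigma\beta$. The non-symmetric root $\beta+n\delta$ then gives a hyperbolic indecomposable of dimension $m\delta$.

Otherwise it is some $I$ of sign $+$, and $I[m]$ is self-dual. Choose a symmetric structure on $I[m]$, for $s$ or for $-s$. The adjoint involution preserves the ideal $(\tau)$ of $\operatorname{End}I[m]=\mathbb K[\tau]/(\tau^m)$. Therefore

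$$(\operatorname{im}\tau^{n+1})^\perp=\ker\tau^{n+1}=\operatorname{im}\tau^n .$$

So $I\cong\operatorname{im}\tau^n/\operatorname{im}\tau^{n+1}$ inherits a structure of the same sign. Hence $I[m]$ has sign $+$.

*Suppose $m=2n$.* If some $I[n]$ is not of sign $+$, then $I[n]\oplus\nabla I[n]$ is the required representation. Assume that all $I[n]$ have sign $+$. Then all $I$, and so all $I[j]$, are self-dual.

Infinitely many $I$ have the same sign $\eta$, and their isometry groups are finite. The space of representations for $\eta s$ thus has infinitely many orbits of the same dimension as the group. It follows that $\frac12\eta\ell(\delta)\ge1$.

Suppose some $I[j]$ had sign $-\eta$. Its isometry group has dimension at most $j-1$, so the function $d$ for $-\eta s$ would satisfy $d(j\delta)\ge-(j-1)$. But this value is $-\frac j2\eta\ell(\delta)\le-j$, a contradiction.

So every $I[j]$ has sign $\eta$. Taking $j=n$ gives $\eta=+$, and taking $j=m$ finishes the proof. $\square$

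### 2.3 End of the proofs of Theorems 1 and 2

*Proof of Theorem 1.* Let $D$ be the set of dimension vectors of indecomposable symmetric representations.

On a real node of type G, O or Sp there is one indecomposable, of dimension $\varepsilon_i$. In type S there are two, the zero form and the non-zero form on a line. In type $\Lambda$ there are the zero form on a line and the symplectic plane, of dimensions $\varepsilon_i$ and $2\varepsilon_i$. Thus the elements of $D$ supported on a real node are exactly those of $\Pi$.

Next let $\alpha\in\mathcal F$. Its support in $Q$ is either connected or has two components exchanged by $\sigma$.

- With two components, $\alpha=\beta+\sigma\beta$, where $\beta$ lies in the fundamental region of $Q$. Kac's theorem gives an indecomposable $I$ of dimension $\beta$, and we take $I\oplus\nabla I$.
- If the support is connected and $(\alpha,\alpha)<0$, apply Lemma 2.1.
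- If the support is connected and $(\alpha,\alpha)=0$, it is extended Dynkin. Apply Lemma 2.2.

So $\Pi\cup\mathcal F\subset D$. The reflection $r_i$ negates the vectors supported on $i$ and permutes the other elements of $D$. Hence $D\cup-D$ is $W$-stable, and $W$ preserves the number of indecomposables attached to $\pm\alpha$. This proves $\Phi_+\subset D$ and the statement on real roots.

Conversely, let $\alpha\in D\setminus\mathcal F$. Its support is connected in the graph of nodes, so $(\alpha,\varepsilon_i)>0$ for some $i$. This node is real, because $(\varepsilon_j,\varepsilon_i)\le0$ for $j\ne i$. Either $\alpha$ is supported on $i$ and lies in $\Pi$, or $r_i\alpha$ is a smaller element of $D$. By induction, $\alpha\in\Phi_+$. $\square$

*Proof of Theorem 2.* The same descent applies to a symmetric root of $Q$, and it preserves the signs that occur. It ends at a root supported on a real node or at a root in the fundamental region of $Q$.

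If $\alpha$ is real, the first alternative holds. A node of type G supports no symmetric root. For the other four types, the root and its sign are those listed in (i).

If $\alpha$ is imaginary, we may assume that it lies in the fundamental region, since $W$ preserves parity at fixed vertices. By Section 2.2 we may then replace $\alpha$ by $\alpha'$.

If $\alpha$ is odd at both an orthogonal and a symplectic vertex, it carries no symmetric structure for $s$ or for $-s$. If it is odd at vertices of exactly one of these kinds, choose whichever of $\pm s$ makes them orthogonal. If it is even at all fixed vertices, choose whichever makes $\ell(\alpha)\ge0$. In the last two cases, Lemma 2.1 gives a self-dual indecomposable. $\square$

## Chapter 3. Positivity

By Proposition 1.3, the representations counted by $E_\alpha$ are the sums of pairwise non-isomorphic indecomposables of sign $+$. Equivalently, the identity component of their isometry group is unipotent. Therefore

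$$\sum_\alpha E_\alpha(q)z^\alpha=\prod_{\mathcal O\text{ of sign }+}(1+z^{\dim\mathcal O})=\exp\sum_{n\geq1}\frac1n\sum_\alpha A^+_\alpha(q^n)\big(z^{n\alpha}-z^{2n\alpha}\big).$$

So $E_\alpha$ is a polynomial by Theorem 3.

**Example 3.1.** Take one orthogonal vertex with two fixed loops of sign $+1$, so that we classify pairs of symmetric matrices. In dimension 2 the traces contribute a factor $q^2$. The traceless parts are two vectors in an orthogonal plane. They give an indecomposable when they are independent ($q^3-q^2$ classes) or span an isotropic line ($q+1$ classes). Thus

$$A_2^+=q^2(q^3-q^2+q+1).$$

Adding the $q^4-q^2$ sums of two distinct one-dimensional representations gives $E_2=q^5+q^3$.

Fix $\alpha\in L$ with $\alpha\geq0$. Write $K=K_\alpha$, $\mathbb V=\mathbb V_\alpha$, $d=d(\alpha)$ and $G=K^\circ$. Let $W_G$ be the Weyl group of $G$ and $\nu$ its number of positive roots. Let

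$$\mu:\mathbb V\oplus\mathbb V^*\to\mathfrak g^*,\qquad \mu(v,\xi)(X)=\xi(Xv),$$

be the moment map. We take $p$ sufficiently large for $\alpha$, and $q$ a sufficiently large power of $p$. Fix a non-trivial additive character $\psi$ of $\mathbb F_q$.

In a Cartan subalgebra $\mathfrak t$, a *flat* is an intersection of kernels of weights of $\mathfrak g\oplus\mathbb V$. Call $\lambda\in\mathfrak t^*\subset\mathfrak g^*$ *generic* if it is regular and vanishes on no non-zero flat.

### 3.1 A point count

In this section $F$ is the Frobenius of $(G,\mathbb V)$, possibly twisted by an element of $K$. Let $e$ be the number of $F$-stable $G$-orbits in $\mathbb V$ whose stabilizer has unipotent identity component.

**Proposition 3.2.** *For $w\in W_G$, let $T_w$ be an $F$-stable maximal torus of type $w$, and let $\lambda_w\in(\mathfrak t_w^*)^F$ be generic. Then*

$$q^{d+\nu}e=\frac1{|W_G|}\sum_{w}\operatorname{sgn}(w)\,\frac{|\mu^{-1}(\lambda_w)^F|}{|T_w^F|}.$$

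*Proof.* *Step 1: an invariant function.* Let $Y\in\mathfrak g^F$ be semisimple. Choose an $F$-stable $\mathfrak t\ni Y$ and a generic $\lambda\in(\mathfrak t^*)^F$. The *stratum* of $Y$ is the set of elements of $\mathfrak t^F$ lying in the same flats as $Y$. Let $f(Y)$ be the mean of $\psi\circ\lambda$ over this stratum.

For an $F$-stable flat $\mathfrak p$, the sum of $\psi\circ\lambda$ over $\mathfrak p^F$ is 1 if $\mathfrak p=0$, and 0 otherwise. By Möbius inversion, $f(Y)$ does not depend on $\lambda$.

It does not depend on $\mathfrak t$ either. The smallest flat containing $Y$ consists of the elements that are central in the centralizer of $Y$ and annihilate $\ker(Y|\mathbb V)$. Its subflats are defined by its own weights on $\mathfrak g\oplus\mathbb V$.

So $f$ is $G^F$-invariant. Its sum over $\mathfrak p^F$ is again 1 or 0, according as $\mathfrak p$ is zero or not.

*Step 2: counting orbits.* Put $\Psi(X)=|\ker(X|\mathbb V^F)|$, and let $X_s$ denote the semisimple part of $X$. We claim that

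$$e=\frac1{|G^F|}\sum_{X\in\mathfrak g^F}\Psi(X)f(X_s).\tag{5}$$

The sum equals $\sum_{v\in\mathbb V^F}\sum_{X\in\mathfrak h^F}f(X_s)$, where $H$ is the identity component of the stabilizer of $v$.

For semisimple $Y\in\mathfrak h^F$, apply (A.3) to the connected centralizer of $Y$ in $H$. The number of rational nilpotent elements of $\mathfrak h$ commuting with $Y$ is a constant, independent of $Y$, times the number of $F$-stable maximal tori $S\subset H$ with $Y\in\mathfrak s$. The inner sum is therefore a multiple of

$$\sum_S\sum_{Y\in\mathfrak s^F}f(Y).$$

Each $\mathfrak s$ is a flat: in an $F$-stable Cartan subalgebra containing it, it is cut out by the weights occurring in $v$. So the inner sum vanishes unless $H$ is unipotent. In that case it equals $q^{\dim H}$. By Lang's theorem, an $F$-stable orbit with such a stabilizer has $|G^F|/q^{\dim H}$ rational points. This proves (5).

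*Step 3: Fourier transform.* Let $R_T$ be Deligne–Lusztig induction, as in (A.4). Its character formula gives

$$\sum_{X\in\mathfrak g^F}\Psi(X)R_T(h)(X)=\sum_{Y\in\mathfrak t^F}c_T(Y)h(Y).$$

The coefficient $c_T(Y)$ depends only on the centralizer of $Y$ and on $\ker(Y|\mathbb V)$. It is thus constant on strata, so this expression has the same value for $h=f$ and for $h=\psi\circ\lambda$.

By (A.4), $f(X_s)$ is the average of the $R_{T_w}(f)(X)$. Hence (5) becomes

$$e=\frac1{|W_G|}\sum_w\frac1{|G^F|}\sum_X\Psi(X)R_{T_w}(\psi\circ\lambda_w)(X).\tag{6}$$

On the other hand, orthogonality of characters gives

$$|\mu^{-1}(\lambda_w)^F|=q^d\sum_X\Psi(X)\psi(\lambda_w(X)).$$

Average the right side over the $G^F$-orbit of $\lambda_w$, which has $|G^F|/|T_w^F|$ elements, and apply the Fourier formula of (A.4). This shows that $|\mu^{-1}(\lambda_w)^F|/|T_w^F|$ is $\operatorname{sgn}(w)q^{d+\nu}$ times the $w$-th term in (6). $\square$

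### 3.2 Purity

Now let $F$ be the split Frobenius, with $F$-stable $T\subset B\subset G$. Let $\mathfrak t^\circ\subset\mathfrak t^*$ be the generic locus, and consider

$$\pi:\mu^{-1}(\mathfrak t^\circ)/T\to\mathfrak t^\circ .$$

The torus acts with finite stabilizers, because $\lambda$ vanishes on the Lie algebra of the stabilizer of any point of $\mu^{-1}(\lambda)$, and this Lie algebra is a flat.

**Lemma 3.3.** *The sheaf $R^j\pi_!\overline{\mathbb Q}_l$ is geometrically constant and pure of weight $j$.*

*Proof.* We adapt Nakajima's argument from the appendix to [CV]. Let $\mathfrak n$ be the nilradical of $\mathfrak b$, and put

$$\mathcal X=G\times^B\mu^{-1}(\mathfrak n^\perp).$$

This variety is projective over $\mathbb V\oplus\mathbb V^*$ and maps to $\mathfrak t^*$. Linearize it by an ample line bundle on $G/B$ whose character is non-trivial on every subtorus corresponding to a non-zero flat.

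The connected stabilizer of a closed orbit in the semistable locus is reductive and lies in a Borel subgroup. It is therefore conjugate to the subtorus of a flat, and the character must be trivial on it. So it is trivial, and all semistable points are stable.

The moment map of $B$ is smooth at points with finite stabilizer. Hence $\mathcal M=[\mathcal X^{ss}/G]$ is a smooth separated Deligne–Mumford stack, and it is smooth over $\mathfrak t^*$.

For generic $\lambda$, the fibre of $\mathcal X$ is $G\times^T\mu^{-1}(\lambda)$. It is closed in $\mathcal X$ and all its stabilizers are finite. No non-trivial one-parameter subgroup has a limit there, so all its points are stable. Thus $\mathcal M$ extends the family $\pi$, up to passing to coarse spaces.

Let $\mathbb G_m$ scale $\mathbb V\oplus\mathbb V^*$. The coarse space of $\mathcal M$ is projective over an affine variety that this action contracts to a point. By the Białynicki-Birula decomposition for stacks [AHR], $\mathcal M$ is filtered by affine space bundles over smooth proper fixed components $\mathcal Z$.

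The weights on $\mathfrak t^*$ are positive and $\mathcal M\to\mathfrak t^*$ is smooth. So the coordinates of $\mathfrak t^*$ extend, locally on $\mathcal Z$, to homogeneous coordinates on each such bundle. Each piece is therefore an affine space bundle over $\mathcal Z\times\mathfrak t^*$, and its $j$-th compactly supported direct image is constant and pure of weight $j$.

The connecting maps between the pieces vanish for weight reasons. Extensions of constant $\overline{\mathbb Q}_l$-sheaves on affine space are geometrically constant. $\square$

### 3.3 End of the proof of Theorem 4

Let $\mathcal H^j$ be the fibre of the constant sheaf in Lemma 3.3. The group $W_K=N_K(T)/T$ acts on the family $\pi$. It therefore acts on $\mathcal H^j$, commuting with $F$.

Write $W_K=W_G\rtimes C$, where $C\cong K/G$ is the stabilizer of $B$. Extend $\operatorname{sgn}$ to $W_K$ by making it trivial on $C$.

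The number of $F$-stable $K$-orbits counted by $E_\alpha$ is the average, over $c\in C$, of the number $e$ for the Frobenius $cF$. Apply Proposition 3.2 to each $cF$. By Lang's theorem, its $w$-th quotient is the number of $wcF$-fixed points in a fibre of $\pi$. The Lefschetz trace formula now gives

$$q^{d+\nu}E_\alpha(q)=\frac1{|W_K|}\sum_{n\in W_K}\operatorname{sgn}(n)\sum_j(-1)^j\operatorname{tr}(nF\mid\mathcal H^j)=\sum_j(-1)^j\operatorname{tr}(F\mid\mathcal H^j_{\operatorname{sgn}}),$$

where the subscript denotes the isotypic component.

The same identity holds with $q$ and $F$ replaced by $q^m$ and $F^m$, for every $m\ge1$. By purity, eigenvalues in different degrees cannot cancel. Since $E_\alpha$ is a polynomial, comparison of the two sides as functions of $m$ gives

$$E_\alpha(q)=\sum_j\dim\mathcal H^{2j}_{\operatorname{sgn}}\;q^{\,j-d-\nu}.$$

So the coefficients of $E_\alpha$ are non-negative integers. $\square$

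## Appendix. Results used

**(A.1) Quivers** [K1], [K2]. The dimension vectors of the indecomposables are the positive roots, and a real root carries exactly one. The number $A_\beta(q)$ of absolutely indecomposables over $\mathbb F_q$ is a polynomial independent of the orientation. If $x$ has no loop and $\beta$ is not supported on $x$, then $A_{r_x\beta}=A_\beta$.

Every non-zero $\beta\ge0$ with connected support and $(\beta,e_x)\le0$ for all $x$ is a root. If also $(\beta,\beta)=0$, its support is extended Dynkin and $\beta$ is a multiple of $\delta$.

**(A.2) Extended Dynkin quivers** ([DR]; for an oriented cycle this is the Jordan normal form). If $\beta$ is a positive root, so is $\beta+n\delta$ for $n\geq0$. There are infinitely many indecomposables $I$ of dimension $\delta$, and each has $\operatorname{End}I=\mathbb K$.

For each $I$ there is a unique indecomposable $I[m]$ filtered by $m$ copies of $I$. These are all the indecomposables of dimension $m\delta$. We have $\operatorname{End}I[m]=\mathbb K[\tau]/(\tau^m)$ and $\ker\tau^j=\operatorname{im}\tau^{m-j}$. The successive quotients of this filtration are isomorphic to $I$.

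**(A.3) Nilpotent elements and tori** [Sp], [St]. Let $H$ be a connected linear algebraic group over $\mathbb F_q$, with maximal torus $S$. Its Lie algebra has $q^{\dim H-\dim S}$ rational nilpotent elements. The group $H$ has $q^{\dim H-\dim Z_H(S)}$ rational maximal tori. Both formulas follow from the reductive case by passing to the quotient by the unipotent radical.

**(A.4) Deligne–Lusztig induction** [DL], [Ka], [Le]. Let $G$ be connected reductive and $p$ large. For a function $h$ on $\mathfrak t^F$, put

$$R_T(h)(X)=\frac1{|Z^F|}\sum_{\substack{g\in G^F\\ g^{-1}X_sg\in\mathfrak t}}Q^{Z}_{gTg^{-1}}(X_n)\,h(g^{-1}X_sg).$$

Here $Z$ is the connected centralizer of $X_s$, $X_n$ is the nilpotent part of $X$, and $Q$ is the Green function. The average of the $R_{T_w}(1)$ over $w\in W_G$ is 1. For regular $\lambda\in(\mathfrak t_w^*)^F$,

$$\sum_{\lambda'\in G^F\lambda}\psi(\lambda'(X))=\operatorname{sgn}(w)\,q^{\nu}\,R_{T_w}(\psi\circ\lambda)(X).$$
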